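# A short proof of a (2+ε)-approximation for weighted Nash social welfare with submodular valuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bei, Feng, Hu, Li and Zhang gave a randomized $(3.56+\varepsilon)$-approximation for weighted Nash social welfare with monotone submodular valuations. Their algorithm rounds a configuration LP, and its analysis is computer-assisted. We prove a stronger theorem by an elementary argument: a deterministic ascending auction achieves ratio $2+\varepsilon$, in time polynomial in the input size and $1/\varepsilon$. The analysis consists of one calculus lemma and two invariants. It also shows that the integrality gap of the configuration LP is at most $2$.

## 1. Introduction

There are $n$ agents and a set $M$ of $m$ indivisible items. Agent $i$ has a weight $w_i>0$, where $\sum_i w_i=1$. She also has a monotone submodular valuation $v_i:2^M\to\mathbb R_{\ge0}$, given by a value oracle. The goal is to partition $M$ into bundles $S_1,\dots,S_n$ that maximize the *weighted Nash social welfare*
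$$\mathrm{NSW}(S)=\prod_i v_i(S_i)^{w_i}.$$
Let $\mathrm{OPT}$ denote the maximum. For running times, we assume that weights and values are rationals whose numerators and denominators have at most $B$ bits.

### Previous results

For equal weights, Li and Vondrák [LV21] gave the first constant-factor approximation. Garg, Husić, Li, Végh and Vondrák [GHLVV23] obtained ratio $4+\varepsilon$ by matching, local search and rematching. Chekuri, Kulkarni, Mehta and Vondrák [CKMV25] gave a simple relaxation-based algorithm with ratio $5$.

For arbitrary weights, the ratio of [GHLVV23] is $O(n\max_i w_i)$. Feng and Li [FL25] obtained $e^{1/e}+\varepsilon$ for additive valuations using a configuration LP. Feng, Hu, Li and Zhang [FHLZ25] used this LP to obtain the first constant for submodular valuations, $233+\varepsilon$.

Bei, Feng, Hu, Li and Zhang [BFHLZ25] improved this to a randomized $(3.56+\varepsilon)$-approximation, whose running time is a polynomial of degree $\mathrm{poly}(1/\varepsilon)$. They also showed that the integrality gap of the LP lies between $2^{\ln2}\approx1.617$ and $3.45$. To our knowledge, $3.56+\varepsilon$ is the best previous ratio, even for equal weights; see the account in [CFHLZ26], from November 2026. Any constant ratio below $e/(e-1)$ is NP-hard to achieve [GKK23].

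### What is new

**Theorem 1.** *For every $\varepsilon\in(0,1]$, there is a deterministic algorithm that finds an allocation $S$ with*
$$\mathrm{NSW}(S)\ge \frac{\mathrm{OPT}}{2+\varepsilon}.$$
*It makes $O(m(n+m)^2B/\varepsilon)$ value queries and runs in time polynomial in $n$, $m$, $B$ and $1/\varepsilon$.*

Theorem 1 implies the main theorem of [BFHLZ25]. It improves the ratio, removes the randomness, and makes the dependence on $1/\varepsilon$ polynomial. As with the ellipsoid-based algorithm of [BFHLZ25], polynomial time refers to the input size, including the bit length of the numbers. Section 5 also improves the upper bound on the integrality gap from $3.45$ to $2$.

The proof in [BFHLZ25] solves an exponential-size LP with an approximate separation oracle and then applies dependent rounding. Its analysis uses proxy valuations, the multilinear extension, concentration bounds, a series of worst-case reductions and a computer search. The proof below uses none of these and invokes no result from the cited papers. The algorithm keeps integral bundles throughout and does not split the items into large and small ones.

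### Sources of the ideas

Ascending auctions with small price increments are classical [KC82, DGS86, Ber88]. For the *sum* of valuations, it is well known that charging each item its marginal value at the time of acquisition leads to a factor of $2$ [LLN06, DNS10, FKL12]. Primal-dual algorithms that adjust one parameter per agent appear in [CG10, KS23], and auctions for fractional relaxations of Nash social welfare appear in [GHV21].

Our bids are linear in small values and logarithmic in large ones. A function of this shape appears in the convex program of Feng, Hu and Li [FHL26] for additive valuations, which is related to the spending-restricted equilibria of [CG18].

The new step is to combine such bids with a falling target for each agent, and to let an agent buy only while she is below her target.

## 2. The auction

Write $v_i(j\mid S)=v_i(S\cup\{j\})-v_i(S)$. This marginal value is nonnegative and does not increase as $S$ grows. Adding the items of $T$ to $S$ one at a time therefore gives
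$$v_i(T)\le v_i(S\cup T)\le v_i(S)+\sum_{j\in T}v_i(j\mid S). \tag{1}$$
We use the convention $\ln0=-\infty$.

By (1) with $S=\emptyset$, we have $\mathrm{OPT}>0$ exactly when the agents with $v_i(\emptyset)=0$ can be matched to distinct items that they value positively. This is a bipartite matching test. If it fails, every allocation is optimal. **From now on, assume $\mathrm{OPT}>0$.**

Put
$$\delta=\frac{\varepsilon}{8(n+m)},\qquad c=\ln2-\frac12>0,\qquad
\psi(z)=\begin{cases}z/2,&0\le z\le1,\\ \ln(1+z)-c,&z\ge1.\end{cases}$$

The algorithm maintains disjoint bundles $S_i$, a *target* $t_i>0$ for each agent, and a *price* $p_j$ for each item. We write $p(T)=\sum_{j\in T}p_j$.

> **Start** with $S_i=\emptyset$ and $t_i=v_i(M)$ for all $i$, and $p_j=0$ for all $j$.
>
> **While** some agent $i$ has $v_i(S_i)<t_i$, form her *bids*
> $$b_j=w_i\,\psi\!\left(\frac{v_i(j\mid S_i)}{t_i}\right)\qquad(j\in M)$$
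> and make one of the following two moves.
>
> - **Buy** an item $j$. This is allowed if $b_j\ge p_j+\delta$. Move $j$ into $S_i$, taking it from its owner if it has one, and raise $p_j$ by $\delta$.
> - **Concede.** This is allowed if $b_j\le p_j+2\delta$ for all $j$. Lower $t_i$ so that $w_i\ln t_i$ falls by an amount in $[\delta,2\delta]$.
>
> **Return** the bundles, after giving any unowned items to an arbitrary agent.

At least one move is always allowed, and all choices may be made arbitrarily. The slack between $\delta$ and $2\delta$ is there only to permit finite-precision arithmetic.

Prices never fall and targets never rise. An agent bids $0$ on her own items, so the price of an item changes only when it gets a new owner. Once bought, an item always has an owner. Hence, at all times,
$$p(M)=\sum_i p(S_i). \tag{2}$$

## 3. Analysis

**Lemma 2.** *The function $\psi$ is increasing and satisfies $\psi(z)\le z/2$. Moreover:*

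*(a) $\ln(1+z_1+\dots+z_k)\le c+\psi(z_1)+\dots+\psi(z_k)$ for all $z_1,\dots,z_k\ge0$.*

*(b) $s/2+\psi(z)\le \frac12+\ln\max\{1,s+z\}$ for all $s\in[0,1]$ and $z\ge0$.*

*Proof.* We have $\psi(0)=0$ and $\psi'(z)=1/\max\{2,1+z\}$. So $\psi$ is increasing, concave and at most $z/2$.

(a) On $[0,1]$, $\psi$ is the tangent at $z=1$ to the concave function $\ln(1+z)-c$. Thus $\ln(1+z)\le c+\psi(z)$ for all $z\ge0$. Since $\psi$ is concave and $\psi(0)=0$, it is subadditive, and (a) follows.

(b) For $z\le1-s$, the left side equals $(s+z)/2\le\frac12$. For $z>1-s$, the derivative of the left side in $z$ is at most $1/(1+z)$. This is at most $1/(s+z)$, the derivative of the right side. ∎

The first invariant says that any bundle worth much more than an agent's target is expensive.

**Lemma 3.** *At all times, for every agent $i$ and every $T\subseteq M$,*
$$w_i\ln v_i(T)\le w_i(\ln t_i+c)+p(T)+2\delta(|T|+1).$$

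*Proof.* This holds initially, because $v_i(T)\le v_i(M)=t_i$. The right side decreases only when $i$ concedes, so consider the moment just before such a move.

Put $z_j=v_i(j\mid S_i)/t_i$. Since $v_i(S_i)<t_i$, inequality (1) gives $v_i(T)\le t_i\,(1+\sum_{j\in T}z_j)$. By Lemma 2(a) and the condition for conceding,
$$w_i\ln v_i(T)\le w_i(\ln t_i+c)+\sum_{j\in T}b_j\le w_i(\ln t_i+c)+p(T)+2\delta|T|.$$
The move then lowers $w_i\ln t_i$ by at most $2\delta$. ∎

The second invariant says that an agent's own bundle costs more than $w_i/2$ only to the extent that its value exceeds her target. Define
$$V_i=\max\{t_i,\,v_i(S_i)\}.$$

**Lemma 4.** *At all times, for every agent $i$,*
$$p(S_i)\le w_i\left(\frac12+\ln\frac{V_i}{t_i}\right).$$

*Proof.* This is clear if $S_i=\emptyset$. Otherwise, list the items of $S_i$ as $j_1,\dots,j_k$, in the order of their most recent purchases. Below, "bought" refers to these purchases. Put
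$$a_r=v_i(j_r\mid\{j_1,\dots,j_{r-1}\}),$$
and let $t\ge t_i$ be the target of $i$ when she bought $j_k$.

When she bought $j_r$, her bundle contained $j_1,\dots,j_{r-1}$, and her target was at least $t$. By submodularity, her bid was at most $w_i\psi(a_r/t)$. The new price of $j_r$ was at most this bid, and it has not changed since. So
$$p_{j_r}\le w_i\,\psi(a_r/t)\qquad(r=1,\dots,k).$$

Put $s=(a_1+\dots+a_{k-1})/t$ and $z=a_k/t$. Just before she bought $j_k$, her bundle contained $j_1,\dots,j_{k-1}$ and was worth less than $t$. Hence $s\le1$. Also $s+z\le v_i(S_i)/t\le V_i/t_i$.

Now apply $\psi(x)\le x/2$ to the first $k-1$ items, and then Lemma 2(b):
$$\frac{p(S_i)}{w_i}\le\frac s2+\psi(z)\le\frac12+\ln\max\{1,s+z\}\le\frac12+\ln\frac{V_i}{t_i}.\qquad∎$$

### The approximation ratio

Let $O_1,\dots,O_n$ be an optimal allocation. Sum Lemma 3 over all agents, with $T=O_i$ for agent $i$. Since $\sum_iw_i=1$ and $2\delta(m+n)=\varepsilon/4$, we get
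$$\ln\mathrm{OPT}\le\sum_iw_i\ln t_i+c+p(M)+\frac\varepsilon4. \tag{3}$$
By (2) and Lemma 4, $p(M)\le\frac12+\sum_iw_i\ln(V_i/t_i)$. Substitute this into (3). The terms $\ln t_i$ cancel and $c+\frac12=\ln2$, so **at all times**
$$\ln\mathrm{OPT}\le\sum_iw_i\ln V_i+\ln2+\frac\varepsilon4. \tag{4}$$

When the auction stops, $V_i=v_i(S_i)$ for every $i$. Then (4) gives
$$\mathrm{OPT}\le2e^{\varepsilon/4}\,\mathrm{NSW}(S)\le(2+\varepsilon)\,\mathrm{NSW}(S).$$
Handing out the unowned items does not decrease the welfare.

### The number of moves

Inequality (4) also proves termination. Let
$$\Lambda=\sum_iw_i\ln\frac{v_i(M)}{v_i(O_i)}.$$
All positive values lie in $[2^{-B},2^B]$, so $\Lambda\le2B$. Since $\ln2+\varepsilon/4<1$, inequality (4) yields
$$\sum_iw_i\ln\frac{v_i(M)}{V_i}\le\Lambda+1.$$
Every term on the left is nonnegative. An agent $i$ who is about to move has $V_i=t_i$, and therefore
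$$w_i\ln\frac{v_i(M)}{t_i}\le\Lambda+1. \tag{5}$$

The left side of (5) starts at $0$ and grows by at least $\delta$ with each concession of $i$. So each agent concedes at most $(\Lambda+1)/\delta+1\le(\Lambda+2)/\delta$ times.

Every bid is at most $w_i\psi(v_i(M)/t_i)$. By Lemma 2(b) with $s=0$ and by (5), this is at most $\Lambda+2$. So no price exceeds $\Lambda+2$, and each item is bought at most $(\Lambda+2)/\delta$ times.

The auction therefore stops after at most
$$\frac{(n+m)(\Lambda+2)}{\delta}=O\!\left(\frac{(n+m)^2B}{\varepsilon}\right)$$
moves. Each move takes $O(m)$ value queries, and the setup takes $O(nm)$.

## 4. Finite precision

It remains to check that each move takes polynomially many bit operations. We may assume that $1/\varepsilon$ is an integer. Prices are integer multiples of $\delta$ and are stored exactly.

*Storing targets.* Store $x_i=t_i/v_i(M)$ as a binary floating-point number with a mantissa of $O(\log(1/\delta))$ bits. By (5) and the size of a concession, we always have
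$$0\le\ln(1/x_i)\le(\Lambda+2)/w_i\le(2B+2)2^B.$$
So the exponent has $O(B)$ bits. The ratio $v_i(S_i)/v_i(M)$ is either $0$ or a rational in $[2^{-2B},1]$. Hence the test $v_i(S_i)<t_i$ can be made exactly in polynomial time, by inspecting the exponent first.

*Choosing a move.* The bid for an item of zero marginal value is $0$. For the other items, note that $y\mapsto\psi(e^y)$ is $1$-Lipschitz. By evaluating logarithms to polynomially many bits, we thus obtain estimates $\hat b_j$ with $|\hat b_j-b_j|\le\delta/2$. If $\hat b_j\ge p_j+3\delta/2$ for some $j$, then buying $j$ is allowed. Otherwise conceding is allowed.

*Conceding.* Replace $x_i$ by a floating-point number within a factor $e^{\delta/2}$ of $x_i\,e^{-3\delta/(2w_i)}$. To find one, approximate the binary logarithm of this quantity to a small constant fraction of $\delta$, and exponentiate only its fractional part. Since $w_i\le1$, this lowers $w_i\ln t_i$ by an amount in $[\delta,2\delta]$.

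This completes the proof of Theorem 1. ∎

## 5. The integrality gap

The configuration LP of [FL25, FHLZ25, BFHLZ25] has a variable $y_{i,T}\ge0$ for each agent $i$ and each bundle $T$ with $v_i(T)>0$. It maximizes $\sum_{i,T}y_{i,T}\,w_i\ln v_i(T)$ subject to
$$\sum_Ty_{i,T}=1\quad\text{for every agent }i,\qquad \sum_i\sum_{T\ni j}y_{i,T}=1\quad\text{for every item }j.$$
Let $\mathrm{LP}$ be its optimal value.

**Corollary 5.** *For every instance with $\mathrm{OPT}>0$, we have $e^{\mathrm{LP}}\le2\,\mathrm{OPT}$.*

*Proof.* Let $y$ be an optimal solution. Multiply the inequality of Lemma 3 by $y_{i,T}$ and sum over $i$ and $T$. This gives (3), and hence (4), with $\mathrm{LP}$ in place of $\ln\mathrm{OPT}$. The auction terminates even for real-valued data, because $\Lambda$ is finite. Its output $S$ therefore satisfies
$$e^{\mathrm{LP}}\le(2+\varepsilon)\,\mathrm{NSW}(S)\le(2+\varepsilon)\,\mathrm{OPT}.$$
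Let $\varepsilon\to0$. ∎

Together with the lower bound of [BFHLZ25], this places the integrality gap between $2^{\ln2}\approx1.617$ and $2$.
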